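\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\m}{\mathbf{m}}
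\newcommand{\eps}{\varepsilon}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\title{Intrinsic Mirrors under Volume Preserving Birational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given the function field of a rationally connected variety and a logarithmic volume form, we construct a commutative associative algebra with a theta basis, whose structure constants are nonnegative integers counting formal disks. We prove that the Gross-Siebert mirror algebra of every simple normal crossings model is a specialization of this one algebra, with no positivity assumption on the boundary. The specialization is a mirror map, with one factor for each divisor along which the volume form has neither a zero nor a pole.
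\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The intrinsic mirror construction of Gross and Siebert \cite{GS} attaches an algebra $R_{(X,D)}$ to a log Calabi-Yau pair $(X,D)$. It has a basis of theta functions $\vartheta_p$, and its structure constants $N^A_{p,q,r}$ are punctured Gromov-Witten invariants. The set indexing the basis depends only on the function field of $X$ and on the volume form. One would like to know to what extent the same is true of the product.

Johnston \cite{Joh1} answered this question for log \'etale modifications, by extending the theorem of Abramovich and Wise \cite{AW} to punctured maps. Such modifications leave the interior $U=X\setminus D$ and the log tangent bundle unchanged. Most birational maps preserving the volume form are not of this kind: examples are flops, and blow-ups along subvarieties of $D$ which are not strata. Under these maps the obstruction theories are not compatible, and rational curves which contribute to the invariants of one model may be absent from the other. We will show that these contributions can be collected into a substitution of variables, and that what remains is a birational invariant.

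Let $\kk$ be an algebraically closed field of characteristic $0$, and let $F$ be the function field of a rationally connected variety of dimension $n\ge 2$. Fix a nonzero rational $n$-form $\omega$ having at most a simple pole along every prime divisor over $F$. A \emph{model} of $(F,\omega)$ is a smooth projective variety $X$ with function field $F$, together with a simple normal crossings divisor $D=\sum D_i$, such that $\omega$ is regular and nowhere zero on $U=X\setminus D$. Then
\[
K_X+D\sim \operatorname{div}(\omega)+D=\sum a_iD_i,\qquad a_i\ge 0,
\]
so $R_{(X,D)}$ is defined. Every rationally connected simple normal crossings pair with $K_X+D$ linearly equivalent to an effective divisor supported on $D$ arises in this way. By \cite{KX}, this includes all pairs with $K_X+D\sim 0$ and a zero dimensional stratum.

Two sets of valuations are attached to $(F,\omega)$. The first is the set $B(\ZZ)$ indexing the theta functions. It consists of the trivial valuation $0$ and the positive multiples of the divisors along which $\omega$ has a pole. The second is
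\[
\cE=\{\text{prime divisors over $F$ along which $\omega$ has neither a zero nor a pole}\}.
\]
On a given model, $\cE$ contains the prime divisors of $U$, which we call \emph{interior}. Its other elements have centers in $D$.

In Section \ref{sec:disks} we define \emph{disks}. Informally, a disk is a formal arc depending on a parameter $\eps$, with contact order $p$ at $t=0$ and $q$ at $t=\eps$. It becomes a generic arc of contact order $r$ when $\eps=0$, and away from the two marked points it meets only divisors in $\cE$. Its \emph{type} $\m$ records the number $m_E$ of times that it meets each $E\in\cE$. Types generate a monoid $\sQ$, and we write $\nu^{\m}_{p,q,r}$ for the number of disks of type $\m$ up to reparametrization. The definition uses neither a model nor a virtual class.

\begin{theorem}\label{thm1}
The numbers $\nu^\m_{p,q,r}$ are finite, and the rule
\[
\vartheta_p\cdot\vartheta_q=\sum_{r\in B(\ZZ)}\sum_{\m\in\sQ}\nu^{\m}_{p,q,r}\,\mathbf z^{\m}\vartheta_r
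\]
is commutative and associative, with unit $\vartheta_0$.
\end{theorem}

Associativity means that the coefficient of each $\mathbf z^\m\vartheta_r$ in a triple product is a finite sum, independent of the bracketing. We call this product the \emph{universal mirror algebra} of $(F,\omega)$.

For a model $X$, choose a finitely generated saturated monoid $Q_X\subset\Hom(\Pic X,\ZZ)$ which contains the effective curve classes and has no nonzero units. Let $\Lambda_X$ be the completion of $\QQ[Q_X]$ at its maximal monomial ideal. A type $\m$ has a curve class $A_X(\m)\in Q_X$. In Section \ref{sec:mult} we attach to each $E\in\cE$ a series $g_E\in\Lambda_X$, which counts virtually the rational tails in $(X,D)$ that can be attached to a curve crossing $E$ at its generic point. Our main result is the following.

\begin{theorem}\label{thm2}
Let $(X,D)$ be any model of $(F,\omega)$. The formula
\[
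\chi_X(\m)=z^{A_X(\m)}\prod_{E\in\cE}g_E^{\,m_E}
\]
defines a homomorphism from $\sQ$ to the multiplicative monoid of $\Lambda_X$. For all $p,q,r\in B(\ZZ)$ we have
\begin{equation}\label{eq:main}
\sum_{A\in Q_X}N^A_{p,q,r}\,z^A=\sum_{\m\in\sQ}\nu^\m_{p,q,r}\,\chi_X(\m),
\end{equation}
with finitely many terms on the right contributing to each $z^A$. Thus $R_{(X,D)}$ is the specialization of the universal mirror algebra along $\chi_X$.
\end{theorem}

Pairs related by a volume preserving birational map therefore have mirror families pulled back from a single family, compatibly with theta functions. The group of volume preserving birational automorphisms acts on this family. The series $g_E$ has constant term $1$ if $E$ is interior and $0$ otherwise, and it does not depend on $p$, $q$ or $r$.

The corrections $g_E$ cannot be omitted. The numbers $\nu^\m_{p,q,r}$ are nonnegative, whereas Gross and Siebert point out in the introduction of \cite{GS} that $N^A_{p,q,r}$ can be negative. The simplest nontrivial correction occurs for a $(-2)$-curve $E$ in the interior of a surface, where $g_E=1+z^{[E]}+\cdots$, see Example \ref{ex:A1}.

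Say that a model has \emph{nef boundary} if some divisor $\sum b_iD_i$ with all $b_i>0$ is nef. In this case the substitution becomes an invertible change of coordinates. Let $R^{\mathrm{disk}}_{(X,D)}$ be the algebra defined by keeping only the disks all of whose divisors $E$ are interior, and weighting them by $z^{A_X(\m)}$.

\begin{corollary}\label{cor1}
Suppose that $(X,D)$ has nef boundary.
\begin{enumerate}
\item After rescaling theta functions by units, $R_{(X,D)}$ is the base change of $R^{\mathrm{disk}}_{(X,D)}$ along the automorphism $z^A\mapsto z^A\prod_{E\text{ interior}} g_E^{E\cdot A}$ of $\Lambda_X$.
\item If no complete rational curve in $U$ passes through the geometric generic point of a divisor of $U$, then $R_{(X,D)}=R^{\mathrm{disk}}_{(X,D)}$. In particular, every $N^A_{p,q,r}$ is then a nonnegative integer.
\item Let $(X',D')$ be another model with nef boundary, such that $U\dashrightarrow U'$ is an isomorphism in codimension one. Then $R^{\mathrm{disk}}_{(X,D)}$ and $R^{\mathrm{disk}}_{(X',D')}$ have the same structure constants, the class $A_X(\m)$ corresponding to $A_{X'}(\m)$.
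\end{enumerate}
\end{corollary}

Parts (1) and (3) form a crepant transformation theorem for intrinsic mirrors, valid for flops of any kind and in any dimension.

The closest earlier results assume that $U$ is affine or proper over an affine variety. Keel and Yu \cite{KY} construct a mirror algebra from naive counts of analytic disks when $U$ is affine and contains a dense torus, and Johnston \cite{Joh2} compares it with $R_{(X,D)}$. Keel, White and Yu \cite{KWY} extend the construction to $U$ proper over an affine variety, using virtual counts when $U$ contains complete rational curves. They note that the independence of the compactification and the positivity enjoyed by their naive counts are not known for the Gross-Siebert algebra. Budur \cite{Bud} defines a product for affine $U$ by colliding formal loops, which is close in spirit to our disks. He identifies it with $R_{(X,D)}$ at $z^A=1$ when $D$ is anticanonical, maximal and supports an ample divisor, and the mirror is smooth. In other directions, Arg\"uz and Gross \cite{AG} compute the canonical wall structure for blow-ups of toric varieties along hypersurfaces in the boundary, and Keating and Ward \cite{KW} construct a symplectic mirror to the birational class of the two dimensional torus. The series $g_E$ are analogues of the sphere bubble corrections $1+\delta_i$ which Chan, Lau, Leung and Tseng \cite{CLLT} relate to the mirror map of a semi-Fano toric manifold.

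We do not treat degenerations, pairs which are not rationally connected, or non-integral $a_i$, all of which are allowed in \cite{GS}. We also do not give a closed formula for $g_E$, or decide whether it depends only on $U$ when the boundary is not nef.

We start by pulling $\omega$ back to a log curve and differentiating in the directions of its field of definition. This shows that tails can only be attached at divisors in $\cE$, and that such an attaching point cannot break up under deformation. The use of the volume form to control generic curves is modeled on the skeletal curves of \cite{KY}. We then represent disks by rational curves in a model, lying in the generic fiber of a proper one parameter family of log maps. The central step is to show that the virtual contribution of the tails on such a curve is a product of local factors. For this we pass to curves of higher genus, and deform the given curve through complete intersections, using combs as in \cite{Kol,GHS} to remove obstructions. Finally, we identify the special fiber of the one parameter family with the moduli space of Gross and Siebert.

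\section{Logarithmic and birational preliminaries}

All fields contain $\kk$, and all embeddings, derivations and differentials are over $\kk$ unless we say otherwise.

For a divisorial valuation $v=c\ord_G$ of $F$, with $c$ a positive integer, put $a(v)=c(1+\ord_G\omega)\ge0$. Thus $B(\ZZ)\setminus\{0\}$ is defined by $a=0$, and $\cE$ by $a=1$. On a model, $B(\ZZ)$ is the set of integral monomial valuations along strata of the divisors with $a_i=0$. It is therefore the index set of \cite{GS}, and its elements are determined by their contact orders with $D$. An element of $\cE$ whose center meets $U$ is interior, since $\omega$ vanishes along every exceptional divisor over $U$.

Let $\cO$ be a domain and $\varphi\colon F\to\operatorname{Frac}\cO$ an embedding. Write $\omega=g\,dx_1\wedge\dots\wedge dx_n$. For derivations $\delta_1,\dots,\delta_n$ of $\cO$, put
\[
\omega_\varphi(\delta_1,\dots,\delta_n)=\varphi(g)\det\bigl(\delta_i\varphi(x_j)\bigr).
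\]
This is the value of $\omega$ on the vectors $\delta_i\varphi$ of the $n$-dimensional space $\operatorname{Der}(F,\operatorname{Frac}\cO)$.

\begin{lemma}\label{lem:val}
Suppose that $\cO$ is a discrete valuation ring, and let $v=\ord\circ\varphi$.
\begin{enumerate}
\item If $v\notin B(\ZZ)\setminus\{0\}$, or if all $\delta_i$ preserve the maximal ideal, then $\omega_\varphi(\delta_1,\dots,\delta_n)\in\cO$.
\item If $v\notin B(\ZZ)$ and some value of $\omega_\varphi$ is a unit, then $v=\ord_E$ with $E\in\cE$.
\item If $\omega_\varphi$ takes a unit value on derivations preserving the maximal ideal, then $v\in B(\ZZ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v=0$, then $\varphi(F)\subset\cO$ and there is nothing to prove. Otherwise, starting from a model, blow up the center of $v$ repeatedly, working near its generic point. At the $j$th step write $\omega=g_j\omega_j$, with $\omega_j$ a generator of the canonical sheaf at the center. The values of $\omega_\varphi$ lie in $\varphi(g_j)\cO$. If the center never becomes a divisor, then $v(g_j)$ increases strictly, and so $\omega_\varphi=0$.

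Otherwise $v=c\ord_G$. In \'etale coordinates with $G=\{x_1=0\}$, the form $\omega$ is a unit times $x_1^{a}\dlog x_1\wedge dx_2\wedge\dots\wedge dx_n$, where $a=a(\ord_G)$. Its values have order at least $ca-1$, and order at least $ca$ if the $\delta_i$ preserve the maximal ideal. The three claims follow.
\end{proof}

An \emph{arc} over an algebraically closed field $\kappa$ is an embedding $\gamma\colon F\to\kappa((t))$. Its valuation is $\ord_t\circ\gamma$. A \emph{frame} for $\gamma$ is a list of derivations $\delta_1,\dots,\delta_n$ of $\kappa$, acting on the coefficients of power series, such that $\omega_\gamma(\delta_1,\dots,\delta_n)\in\kappa[[t]]^\times$. An arc is \emph{free} if it has a frame. By Lemma \ref{lem:val}, the valuation of a free arc lies in $B(\ZZ)$.

Call an algebraically closed extension of $\kk$ \emph{large} if it has cardinality $2^{|\kk|}$. The field of Puiseux series over a large field is again large.

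\begin{lemma}\label{lem:conj}
Two free arcs with the same valuation $r$, over large fields $\kappa$ and $\kappa'$, correspond under a continuous $\kk[[t]]$-algebra isomorphism $\kappa[[t]]\cong\kappa'[[t]]$.
\end{lemma}

\begin{proof}
Suppose that $r=c\ord_G$, and take coordinates as in the previous proof. Write $\gamma(x_1)=t^cu_1$, and $\gamma(x_i)=u_i$ for $i>1$. The existence of a frame implies that $u_1(0),\dots,u_n(0)$ are algebraically independent. Hence the $u_i$ lie in a coefficient field $\kappa_\gamma$ of $\kappa[[t]]$. Write the completed local ring of $G$ as $\kk(G)[[x_1]]$, with $x_2,\dots,x_n$ in the coefficient field. Since $\kappa_\gamma$ is algebraically closed, $\gamma$ maps $\kk(G)$ into it. Thus, as a map to $\kappa_\gamma((t))$, the arc is determined by an embedding $\kk(G)(u_1)\to\kappa_\gamma$. Any two such embeddings into large fields are isomorphic. For $r=0$, use a coefficient field containing $\gamma(F)$.
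\end{proof}

Put $\cA=\kappa[[s,t]]$. A \emph{deformation} of $\gamma$ is an embedding $\varphi\colon F\to\cA_{(s)}$ reducing to $\gamma$. A \emph{reparametrization} is a continuous $\kk[[s]]$-algebra automorphism of $\cA$ congruent to the identity modulo $s$. It need not fix $\kappa$.

Let $L$ be the algebraic closure of $\kappa((s))$. We call the set of $y\in L$ of positive valuation the \emph{open disk}. Expanding $\varphi$ in powers of $t-y$ gives an arc over $L$, whose valuation we denote by $v_y$. The height one primes of $\cA$ other than $(s)$ are the Galois orbits in the open disk, and the prime $(s)$ induces the trivial valuation on $F$. So a value of $\omega_\varphi$ lies in $\cA$ whenever Lemma \ref{lem:val}(1) applies at each $y$.

The next statement is a form of Zariski's lemma on derivations.

\begin{lemma}\label{lem:rigid}
Let $\varphi$ be a deformation of $\gamma$, and let $\delta_1,\dots,\delta_n$ be continuous derivations of $\cA$ killing $s$. Suppose that $\omega_\varphi(\delta_1,\dots,\delta_n)\in\cA^\times$, and that the values obtained by replacing one $\delta_i$ by $\partial_s$ lie in $\cA$. Then $\varphi=\sigma\gamma$ for a reparametrization $\sigma$. If the $\delta_i$ kill $t$, we can take $\sigma(t)=t$.
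\end{lemma}

\begin{proof}
By Cramer's rule, $\partial_s\varphi=\sum c_i\delta_i\varphi$ with $c_i\in\cA$. The derivation $\partial=\partial_s-\sum c_i\delta_i$ kills $\varphi(F)$, and $\partial s=1$. The operator $\pi=\sum_j(-s)^j\partial^j/j!$ is a ring endomorphism of $\cA$ and of $\kappa((t))[[s]]$. It kills $s$, fixes $\ker\partial$, and is congruent to the identity modulo $s$. Hence $\varphi=\pi\varphi=\pi\gamma$. Take $\sigma(\sum b_js^j)=\sum\pi(b_j)s^j$ for $b_j\in\kappa[[t]]$.
\end{proof}

We give a model $X$ its divisorial log structure, and write $\cX$ for its Artin fan. The form $\omega$ is a section of $\bigwedge^n\Omega^{\log}_X$. Stable log maps with fixed discrete data form a proper Deligne-Mumford stack \cite{LogGW}. Its virtual class is the virtual pullback \cite{Man} of the fundamental class of the log smooth stack of maps to $\cX$, for the obstruction theory $R\pi_*f^*T_X^{\log}$, see \cite{AW}. The degree of $D_i$ on a log map is the sum of the contact orders of the markings with $D_i$. We refer to this as the balancing condition.

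Finally we recall the definition of $N^A_{p,q,r}$ from \cite[\S3]{GS}. Let $\beta$ be the class of genus zero punctured maps \cite{ACGS} of degree $A$, with contact orders $p$, $q$, $-r$ at points $x_1,x_2,x_{\mathrm{out}}$. Choose a map $\xi$ from the standard log point to $X$ with contact order $r$. It determines a map from $B\mathbb G_m^\dagger$ to the evaluation stack $\mathscr P(X,r)$, and one sets
\[
\sM(X,\beta,\xi)=\sM(X,\beta)\times^{fs}_{\mathscr P(X,r)}B\mathbb G_m^\dagger .
\]
A point of this stack over a fine and saturated log scheme $S$ consists of a punctured map $f$ over $S$, a section $\overline\lambda$ of $\overline{\mathcal M}_S$ whose lifts map to zero in $\cO_S$, and an identification of the torsor of lifts with the conormal torsor of $x_{\mathrm{out}}$. These satisfy one condition: if $\lambda$ is the lift corresponding to a local coordinate $u$ at $x_{\mathrm{out}}$, then
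\begin{equation}\label{eq:constraint}
f|_{x_{\mathrm{out}}}\text{ is the map $\xi$, with the generator of the log point sent to }\lambda/u.
\end{equation}
The same data with target $\cX$ form a pure dimensional stack $\fM^{ev}(\cX,\beta,\xi)$. The number $N^A_{p,q,r}$ is the degree of the virtual pullback of its fundamental class to $\sM(X,\beta,\xi)$, for the obstruction theory $R\pi_*(f^*T^{\log}_X(-x_{\mathrm{out}}))$. It is independent of $\xi$, and unchanged by extension of the ground field.

\section{Rational tails and the volume form}

Let $f\colon C\to X$ be a log map over a fine and saturated log point $S$, with algebraically closed underlying field $L$. Write $\Omega_S$ and $\Omega_C$ for the log differentials over $\kk$. We have $\Omega_S\cong\Omega_L\oplus(\overline{\mathcal M}^{gp}_S\otimes L)$, and a locally split exact sequence
\begin{equation}\label{eq:forms}
0\to\Omega^n_S\otimes\cO_C\to\Omega^n_C\to\Omega_S^{n-1}\otimes\omega_C(\text{markings})\to0 .
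\end{equation}
The pullback $f^*\omega$ is a section of $\Omega_C^n$. At any point where it is nonzero, it is a decomposable form spanning the top exterior power of the image of $df$.

A \emph{tree} in $C$ is a connected subcurve $T$ of arithmetic genus zero which meets the rest of $C$ in a single node $y$, and whose contracted components have at least three nodes or markings. A \emph{tail} is a tree without markings. We also regard a genus zero stable log map with just one marking $y$ as a tail.

Suppose that the branch at $y$ outside $T$ defines an arc, with local coordinate $t$ and valuation in $B(\ZZ)$. Then the value of $f^*\omega$ at $y$ has the form
\begin{equation}\label{eq:value}
\alpha_0+\dlog t\wedge\beta_0\ne0,\qquad \alpha_0\in\Omega_L^n,\quad\beta_0\in\Omega_L^{n-1}.
\end{equation}
Indeed, if the valuation is trivial then $F$ embeds in $L$, and $\alpha_0\neq0$. If it is $c\ord_G$, then $\kk(G)$ embeds in $L$, and $\beta_0$ is $c$ times the residue of $\omega$ along $G$.

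\begin{lemma}\label{lem:tail}
The form $f^*\omega$ vanishes along every tail. Consequently, no tail is attached to an arc whose valuation lies in $B(\ZZ)$.
\end{lemma}

\begin{proof}
We have $H^0(T,\omega_T(y))=0$. By \eqref{eq:forms}, $f^*\omega|_T$ is therefore a constant element of $\Omega^n_S$. If it were nonzero, the image of $df$ would lie in $\Omega_S$ at every point of $T$. Then $f$ would contract every component of $T$, contradicting stability. The second claim follows from \eqref{eq:value}.
\end{proof}

The \emph{root} of a tree $T$ is its component $T_0$ containing $y$. The \emph{branches} at the root are the markings on $T_0$ and the connected components of the closure of $T\setminus T_0$.

\begin{lemma}\label{lem:branch}
Suppose that a tree is attached to an arc whose valuation lies in $B(\ZZ)$. Then at least two branches at its root contain markings.
\end{lemma}

\begin{proof}
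By Lemma \ref{lem:tail} at least one does. Suppose that there is only one. Choose a coordinate $u$ on $T_0$ which is $0$ at $y$ and $\infty$ at that branch, and write
\[
f^*\omega|_{T_0}=\alpha+\dlog u\wedge\beta,
\]
where $\alpha$ and $\beta$ are rational functions with values in $\Omega^n_S$ and $\Omega_S^{n-1}$. They can have poles only at the points $u=c$ where the other branches are attached. These branches are tails, so $f^*\omega$ vanishes at such points. Since $(u-c)\dlog(u-c)=du-dc$, it follows that $\alpha$ and $\beta$ are regular there too. Hence they are constant.

Let $\lambda\in\mathcal M_S$ be the smoothing parameter of $y$, normalized so that $\dlog t=\dlog\lambda-\dlog u$ at $y$. Comparison with \eqref{eq:value} gives
\[
f^*\omega|_{T_0}=\alpha_0+(\dlog\lambda-\dlog u)\wedge\beta_0 .
\]
At a node $u=c\in L^\times$ the value would be $\alpha_0+(\dlog\lambda-\dlog c)\wedge\beta_0$. This is nonzero, because $\dlog\lambda\notin\Omega_L$. So there are no other branches.

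Now choose a linear form $\zeta$ on $\Omega_S\oplus L\dlog u$ which vanishes on $\Omega_L$ and takes the value $1$ on $\dlog\lambda$ and on $\dlog u$. Contraction with $\zeta$ kills $f^*\omega|_{T_0}$, so $\zeta$ kills the image of $df$. On functions $\zeta$ acts as $u\partial_u$. Thus $f$ contracts $T_0$, which has only two nodes or markings. This is a contradiction.
\end{proof}

We now pass to families. Put $W=X\times\PP^1$, with the log structure pulled back from $X$. A curve in $W$ is \emph{vertical} if it maps to a point of $\PP^1$.

Consider a family of stable log maps to $W$ over $\Spec\kappa[[s]]$, with any fine and saturated log structure on the base. Let $y$ be a point on a component of the special fiber at which that component is \'etale over $\PP^1$, and let $t$ be a coordinate on $\PP^1$ vanishing at the image of $y$. Assume that the component defines an arc $\gamma$ at $y$, and that either nothing or a vertical tree $T$ is attached there. The part of the family specializing to $y\cup T$ lies over $\Spec\cA$ and defines a deformation $\varphi$ of $\gamma$. Its geometric generic fiber is the open disk, with some vertical trees attached.

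\begin{proposition}\label{prop:family}
In this situation the following hold.
\begin{enumerate}
\item Suppose that $\gamma$ has valuation $\ord_E$ with $E\in\cE$, and that $y\cup T$ has no markings. Then $\varphi=\sigma\gamma$ for a reparametrization $\sigma$. In particular, $\varphi$ extends to a morphism from $\Spec\cA$ to every model. Its valuation is $\ord_E$ at the zero of $\sigma(t)$, and is trivial at all other points of the open disk. No tail is attached at those other points.
\item Suppose that $\gamma$ is free, and that the markings specializing to $y\cup T$ have $t$-coordinates in $\kk[[s]]$. At a point of the open disk lying under no marking, the valuation is trivial or equal to $\ord_E$ with $E\in\cE$, and a tail can occur only in the second case. At a point lying under markings, the arc is free. If there is just one such marking, then it does not lie on a tree, and the valuation is its contact order.
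\end{enumerate}
\end{proposition}

\begin{proof}
Let $y'$ be a point of the open disk under no marking. If no tail is attached at $y'$, then $y'$ maps to $U$. If a tail is attached, then Lemma \ref{lem:tail} applies. In both cases $v_{y'}\notin B(\ZZ)\setminus\{0\}$, so $\omega_\varphi$ is regular at $y'$.

In case (1), all values of $\omega_\varphi$ therefore lie in $\cA$. Choose \'etale coordinates $x_i$ at the generic point of $E$, with $E=\{x_1=0\}$. Then $\gamma(x_1)$ is a uniformizer, and the constant terms of $\gamma(x_2),\dots,\gamma(x_n)$ are algebraically independent. Let $\delta_2,\dots,\delta_n$ be derivations of $\kappa$ dual to them. The element $\omega_\varphi(\partial_t,\delta_2,\dots,\delta_n)$ is a unit modulo $s$, hence a unit. Lemma \ref{lem:rigid} gives $\varphi=\sigma\gamma$. Every nonzero element of $\varphi(F)$ is then a unit times a power of $\sigma(t)$, and the remaining claims follow from Lemma \ref{lem:tail}.

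In case (2), let $\delta_1,\dots,\delta_n$ be a frame for $\gamma$. These derivations kill $t$ and the coordinates of the markings. By Lemma \ref{lem:val}(1), $\omega_\varphi(\delta_1,\dots,\delta_n)$ lies in $\cA$. It is a unit modulo $s$, hence a unit. Now apply Lemmas \ref{lem:val}(2) and \ref{lem:tail} at unmarked points. At marked points the $\delta_i$ form a frame, and Lemma \ref{lem:branch} excludes a tree with a single marking.
\end{proof}

\section{Disks and collisions}\label{sec:disks}

Fix a large field $\kappa$ and a free arc $\gamma$ over $\kappa$ with valuation $r$. Such arcs exist by Lemma \ref{lem:exist} below. Let $L$ be the field of Puiseux series in $\eps$ over $\kappa$. We take $s=\eps^{1/e}$, and allow $e$ to be replaced by a multiple.

\begin{definition}\label{def:disk}
Let $p,q\in B(\ZZ)$. A \emph{$(p,q)$-disk} over $\gamma$ is a deformation $\varphi$ of $\gamma$ such that $v_0=p$, $v_\eps=q$, and every other $v_y$ is trivial or equal to $\ord_E$ with $E\in\cE$. Two disks are \emph{equivalent} if they differ by a reparametrization fixing $t$. The \emph{type} of a disk is the formal sum of valuations
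\[
\m=[p]+[q]-[r]+\sum_{E\in\cE}m_E[\ord_E],\qquad m_E=\#\{y: v_y=\ord_E\},
\]
where $[0]=0$. We let $\nu^\m_{p,q,r}$ be the number of equivalence classes of $(p,q)$-disks of type $\m$, and $\sQ$ the monoid generated by all types of disks.
\end{definition}

By Lemma \ref{lem:conj}, these numbers do not depend on $\kappa$ or $\gamma$.

Write $\m=\sum m_v[v]$. For $\psi\in F^\times$, Weierstrass preparation applied to the numerator and denominator of $\varphi(\psi)$ shows that $\sum m_vv(\psi)$ is a finite sum, equal to zero. On any model $X$ we can therefore define a curve class, additive in $\m$, by
\[
H\cdot A_X(\m)=\sum_v m_v\,v(H)\qquad\text{for every divisor $H$ on $X$}.
\]
Taking $H=D$ shows that only finitely many $E$ with $m_E>0$ fail to be interior. We can extract these by a log resolution and omit them from the boundary. Thus there is a model \emph{adapted} to $\m$, meaning that every $E$ with $m_E>0$ is interior. On an adapted model, $\m$ is determined by its part supported on $B(\ZZ)$ and by its class, since
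\begin{equation}\label{eq:mE}
m_E=E\cdot A_X(\m)-\sum_{v\in B(\ZZ)}m_v\,v(E).
\end{equation}

Let $\delta_1,\dots,\delta_n$ be a frame for $\gamma$ and let $\varphi$ be a disk. By Lemma \ref{lem:val}(1), $\omega_\varphi$ takes values in $\cA$ on derivations killing $s$ and $t$. Reduction modulo $s$ and Cramer's rule give
\begin{equation}\label{eq:frame}
\omega_\varphi(\delta_1,\dots,\delta_n)\in\cA^\times,\qquad \delta\varphi\in\textstyle\sum_i\cA\,\delta_i\varphi\quad\text{for every $\delta$ killing $s$ and $t$}.
\end{equation}

To count disks, we represent them by rational curves in a model $X$.

\begin{definition}\label{def:sliced}
A \emph{sliced curve} over $\kappa$ consists of a map $h\colon\PP^1_\kappa\to X$, a finite set $Z\subset\PP^1(\kappa)$ containing $0$, distinct points $w_1,\dots,w_N\in\mathbb A^1(\kk)\setminus Z$ mapping to $U$, and a rational map $\Psi\colon X^N\dashrightarrow\mathbb A^d$ regular at $(h(w_j))_j$, such that:
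\begin{enumerate}
\item $h$ defines a free arc at $0$;
\item away from $Z$, the map $h$ meets $D$ transversely at smooth points;
\item if $\cT_h\subset h^*T_X$ is the sheaf of sections which are logarithmic at $Z$, then $H^1(\cT_h)=0$, and $d\Psi\colon H^0(\cT_h)\to\kappa^d$ is an isomorphism.
\end{enumerate}
We abbreviate $\Psi(h(w_1),\dots,h(w_N))$ to $\Psi(h)$.
\end{definition}

\begin{lemma}\label{lem:exist}
For every $r\in B(\ZZ)$ there is a sliced curve with $Z=\{0\}$ and valuation $r$ at $0$.
\end{lemma}

\begin{proof}
Write $r=c\ord_G$, with $G$ a divisor on a smooth projective variety $Y$ dominating $X$. As $Y$ is rationally connected, it contains a very free curve crossing $G$ transversely at a general point \cite[IV.3]{Kol}. Place that point at $t=0$, precompose with $t\mapsto t^c$, and project to $X$. The resulting map $h$ has contact order $r$. The sheaf $\cT_h$ contains the pullback of $T_Y$ twisted by $-c[0]$, which is globally generated and of full rank. Since we are on $\PP^1$, the sheaf $\cT_h$ is itself globally generated. For $r=0$, start with a general free curve.

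Let $H$ be the component through $h$ of the scheme of maps with contact order $r$ at $0$. Replace $h$ by the generic point of $H$, and embed $\kk(H)$ in $\kappa$. The sections $\delta h$, for derivations $\delta$ of $\kappa$, span $H^0(\cT_h)$. So $n$ of them generate $\cT_h$ at $0$. They form a frame, because $\omega$ generates $\bigwedge^n\Omega^{\log}_X$ at $h(0)$. Evaluation away from $0$ is smooth, so (2) follows from generic smoothness. Finally, evaluation at sufficiently many points $w_j$ is generically finite on $H$. Choose $\Psi$ so that the composite $H\dashrightarrow\mathbb A^d$ is generically \'etale.
\end{proof}

A \emph{$(p,q)$-solution} for a sliced curve $h$ is a map $f\colon\PP^1_L\to X$ with the following properties. It extends to a morphism on $\PP^1_{\kappa[[s]]}\setminus\{s=t=0\}$ with special fiber $h$. It has the same contact orders as $h$ at $Z\setminus\{0\}$, and $\Psi(f)=\Psi(h)$. Its germ at $s=t=0$ is a $(p,q)$-disk.

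For a solution $f$, define a vector bundle $\cT_f$ on $\PP^1_L$ by modifying $f^*T_X$ as follows. At $Z\cup\{\eps\}$ it is $f^*T_X^{\log}$. At a point of the open disk with valuation $\ord_E$ it is the pullback of $T_Y$, for any model $Y$ on which $E$ is a divisor.

\begin{proposition}\label{prop:global}
Let $h$ be a sliced curve, with arc $\gamma$ at $0$.
\begin{enumerate}
\item Every equivalence class of disks over $\gamma$ contains the germ of exactly one solution.
\item A solution of type $\m$ has class $[h]+A_X(\m)$, and $A_X(\m)\in Q_X$.
\item For every solution, $H^1(\cT_f)=0$ and $d\Psi\colon H^0(\cT_f)\to L^d$ is an isomorphism.
\item The numbers $\nu^\m_{p,q,r}$ are finite.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\varphi$ be a disk. Suppose that we have deformed $h|_{\PP^1\setminus0}$ modulo $s^j$, preserving $\Psi$ and the contact orders at $Z\setminus\{0\}$, so that the deformation agrees with $\varphi$ over $\kappa((t))[s]/s^j$. As $\PP^1\setminus 0$ is affine, the deformation lifts modulo $s^{j+1}$, and the lifts form a torsor under $H^0(\PP^1\setminus0,\cT_h)$. The difference between a lift and $\varphi$ lies in $\cT_h\otimes\kappa((t))$. The $\delta_i\gamma$ form a basis of $\cT_h\otimes\kappa[[t]]$. So applying $\exp(s^j\sum c_i\delta_i)$ to $\varphi$, with $c_i\in\kappa[[t]]$, changes the difference by an arbitrary element of this lattice. Since $H^1(\cT_h)=0$, we can make the difference vanish. The remaining freedom is $H^0(\cT_h)$, which we use to preserve $\Psi$.

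In the limit we obtain a formal map on $\PP^1\setminus0$, and an equivalent disk which agrees with it over $\kappa((t))[[s]]$. Embed $X$ in a projective space, and write the disk in homogeneous coordinates from $\cA$ with no common factor. By \cite{BL}, these coordinates glue modulo each power of $s$ to those of the formal map. We obtain a line bundle with sections on the formal completion of $\PP^1_{\kappa[[s]]}$. These data algebraize, and they define a solution.

For uniqueness, suppose that solutions $f$ and $f'$ have germs $\varphi$ and $\sigma\varphi$. Write $\sigma=\exp(\delta)$, where $\delta$ is divisible by $s$ and kills $s$ and $t$. If $\delta\varphi=0$, then $f=f'$. Otherwise \eqref{eq:frame} gives $\delta\varphi=s^j\sum c_i\delta_i\varphi$, with $j\geq 1$ and some $c_i$ not divisible by $s$. Then $f$ and $f'$ first differ at order $s^j$, and at $0$ their difference is $\sum c_i|_{s=0}\,\delta_i\gamma$. This difference is therefore a nonzero global section of $\cT_h$ killed by $d\Psi$, which is impossible.

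(2) Let $H$ be a divisor on $X$. The intersections of $f$ with $H$ outside the open disk specialize, with multiplicity, to those of $h$ outside $0$. The remaining intersections differ by $H\cdot A_X(\m)$. The class $[f]-[h]$ is effective, because it is the class of the vertical components in the stable limit of the graph of $f$.

(3) At every point of the open disk, the $\delta_if$ are sections of $\cT_f$, and $\omega$ generates $\det\cT_f^\vee$. By \eqref{eq:frame} they form a basis there. Using this basis near $s=t=0$, we extend $\cT_f$ to a vector bundle on $\PP^1_{\kappa[[s]]}$ with special fiber $\cT_h$. The claim follows from cohomology and base change.

(4) Take $X$ adapted to $\m$, and $Z=\{0\}$. Consider maps $\PP^1_L\to X$ of class $[h]+A_X(\m)$, with contact orders $p$ and $q$ at $0$ and $\eps$, and with the given value of $\Psi$. They form a scheme of finite type. By (3), its tangent space at a solution of type $\m$ is zero.
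\end{proof}

We next place the solutions in a proper family. Let $h$ be a sliced curve with $Z=\{0\}$ and valuation $r$, let $p_1,\dots,p_k\in B(\ZZ)$ with $k\ge2$, and let $A\in Q_X$. Let $\sM$ be the stack over $\kappa$ of genus zero stable log maps to $W$ of class $([h]+A,1)$, with the following markings: points $x_i$ of contact order $p_i$, one transverse marking for each point of $h^{-1}(D)\setminus\{0\}$, and one marking of contact order zero for each $w_j$.

Let $\sN\subset\sM$ be the locally closed substack on which $t(x_1)=0$, the last $N$ markings lie over the $w_j$, and $\Psi$ takes the value $\Psi(h)$. We give it the virtual class obtained by Gysin pullback, and put $\eps_i=t(x_i)$ for $i\ge2$. Let $\sN_0\subset\sN$ be the locus of maps consisting of the marked graph of $h$ and one vertical tree over $t=0$ containing all the $x_i$. It is closed in $\sM$, hence proper.

\begin{lemma}\label{lem:collision}
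Near $\sN_0$, the ideal $(\eps_2,\dots,\eps_k)$ is generated by the smoothing parameter of the node at which the tree is attached. This already holds on the stack of underlying marked curves with their maps to $\PP^1$. The locus $\sN_0$ is open in the fiber $\{\eps_2=\dots=\eps_k=0\}$ of $\sN$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the smoothing parameter, and $u$ a coordinate on the root vanishing at the node. On a versal deformation we can normalize these so that $\eps_i=\lambda\,(u(x_i)^{-1}-u(x_1)^{-1})$. By Lemma \ref{lem:branch}, one of the differences in parentheses is a unit. This proves the claims about the ideal. Where the node persists, the horizontal component is a deformation of $h$ with contact order $r$ at $0$ and the same value of $\Psi$. By Definition \ref{def:sliced}(3), it equals $h$.
\end{proof}

We give $\sN_0$ the stack structure of this fiber. Apply lifting of connected components to the closure of $\sN$ in $\sM$. We find that, over an \'etale neighborhood of the origin in $\mathbb A^{k-1}$, there is a proper open and closed substack $\sN'$ of $\sN$ with special fiber $\sN_0$. We use the same name for its base change to $\kappa[[\eps_2,\dots,\eps_k]]$.

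\section{Virtual multiplicities and the mirror map}\label{sec:mult}

Fix a model $X$. In this section we determine the contribution of tails to the virtual class.

\begin{definition}
A \emph{test curve} over an algebraically closed field is a connected nodal curve $\Gamma$ with an unramified map to $W$, together with distinct smooth \emph{special points} $y_1,\dots,y_l$, such that:
\begin{enumerate}
\item the nodes and generic points of $\Gamma$ map to $U\times\PP^1$;
\item at each $y_j$, the curve is \'etale over $\PP^1$ and defines an arc with valuation $\ord_{E_j}$, where $E_j\in\cE$.
\end{enumerate}
Every point over $D$ which is not special is marked, with its contact order. We also allow \emph{auxiliary} markings of contact order zero at smooth points which are not special.
\end{definition}

Choose an ideal $I\subset\cO_X$ with smooth blow-up $Y$, such that each $E_j$ is a divisor on $Y$ and $c_j=\ord_{E_j}I>0$. Let $\sP$ be the stack of deformations of $\Gamma$, with its marked and special points, which preserve the contact orders and satisfy $I\cdot\cO=\cO(-c_jy_j)$ near $y_j$. These conditions are locally closed. Near $\Gamma$, the last one says that the map lifts to $Y\times\PP^1$ near $y_j$, and that $y_j$ is the preimage of $E_j$.

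Apart from the motion of auxiliary markings, the tangent and obstruction spaces of $\sP$ are $H^0(N_\Gamma)$ and $H^1(N_\Gamma)$. Here $N_\Gamma$ is the normal bundle, computed in $Y\times\PP^1$ at the special points and logarithmically at the markings over $D$. We call $\Gamma$ \emph{unobstructed} if $H^1(N_\Gamma)=0$.

For $A\in Q_X$, let $\sM$ now be the stack of stable log maps to $W$ with the genus and markings of $\Gamma$ and with class $[\Gamma]+A$. Let $\sM_\Gamma\subset\sM$ be the closed locus of maps obtained by attaching vertical tails to $\Gamma$ at some of the special points. If it is nonempty, the balancing condition gives
\begin{equation}\label{eq:balance}
D_i\cdot A=-\sum_j\ord_{E_j}(D_i).
\end{equation}
At $y_j$, the form $\omega$ generates $\bigwedge^n\Omega_Y$, and it vanishes to order $\sum_ia_i\ord_{E_j}(D_i)$ as a section of $\bigwedge^n\Omega^{\log}_X$. So if $\Gamma$ is unobstructed, of genus $g$ and with $b$ markings, Riemann-Roch gives
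\[
\dim\sP=(n-2)(1-g)+b+c_1(T_W^{\log})\cdot[\Gamma]+\sum_{i,j}a_i\ord_{E_j}(D_i).
\]
By \eqref{eq:balance}, the last sum is $c_1(T^{\log}_X)\cdot A$. Thus $\dim\sP$ equals the virtual dimension of $\sM$.

Let $\Gamma$ be unobstructed. Stabilization and evaluation give maps, both denoted by $\rho$, from $\sP$ and from $\sM$ to
\[
V=\overline{M}_{g,b}\times W^b .
\]
Choose enough auxiliary markings that the marked curve $\Gamma$ is stable without automorphisms and $\rho|_\sP$ is unramified at $\Gamma$. Note that $\rho(\sM_\Gamma)$ is contained in the single point $\rho(\Gamma)$.

\begin{lemma}\label{lem:local}
There is an \'etale neighborhood $V'$ of $\rho(\Gamma)$ in which the germ of $\sP$ is a smooth connected closed subscheme $\sP'$, and there is an open and closed substack $\sM'\subset\sM\times_VV'$ with fiber $\sM_\Gamma$ over $\rho(\Gamma)$, such that $\rho(\sM')\subset\sP'$.
\end{lemma}

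\begin{proof}
Consider a deformation of a point of $\sM_\Gamma$ over a power series ring in one variable. By Proposition \ref{prop:family}(1) at each $y_j$, it consists of a deformation of $\Gamma$ in $\sP$, with tails attached only at the special points. If $\rho$ is constant on the deformation, then $\Gamma$ does not move, because $\rho|_\sP$ is unramified. So $\sM_\Gamma$ is open and closed in its fiber of $\rho$. As $\rho$ is proper, $\sM'$ exists over an \'etale neighborhood. The description of deformations shows that each irreducible component of $\sM'$ meeting $\sM_\Gamma$ maps into $\sP'$. We remove the other components by shrinking $V'$.
\end{proof}

For dimension reasons there is a rational number $\mu_A(\Gamma)$ with
\[
\rho_*[\sM']^{\vir}=\mu_A(\Gamma)\,[\sP'].
\]
We put $\mu(\Gamma)=\sum_A\mu_A(\Gamma)z^A\in\Lambda_X$. Adding an auxiliary marking pulls both cycles back along the universal curve, so $\mu(\Gamma)$ is independent of these markings. It is also unchanged by extension of the field. If $\Theta$ is a list of functions on $V$ restricting to \'etale coordinates on $\sP$ at $\Gamma$, then Gysin pullback of the point $\Theta(\Gamma)$ gives
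\begin{equation}\label{eq:slice}
\mu_A(\Gamma)=\deg\bigl(\Theta^![\sM]^{\vir}\bigr)\big|_{\sM_\Gamma}.
\end{equation}

\begin{lemma}\label{lem:mu}
The series $\mu(\Gamma)$ can be defined for all test curves, extending the definition above, so that:
\begin{enumerate}
\item $\mu(\Gamma)=1$ if there are no special points;
\item $\mu$ takes the same value on the two geometric fibers of a family of test curves, that is, a family in $\sP$, over a complete discrete valuation ring;
\item if $\Gamma$ is a union of test curves $\Gamma_i$ meeting at nodes, then $\mu(\Gamma)=\prod\mu(\Gamma_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first treat unobstructed curves. If there are no special points, then $\sM_\Gamma$ is empty for $A\ne0$. For $A=0$, the stack $\sM$ agrees with the smooth stack $\sP$ near $\Gamma$. This gives (1).

For (2), suppose that the special fiber is unobstructed, and construct $\sM'$ for it. By properness and the proof of Lemma \ref{lem:local}, the fiber of $\sM'$ over the generic curve $\Gamma_\eta$ is exactly $\sM_{\Gamma_\eta}$. Now apply conservation of number to \eqref{eq:slice}.

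For (3), assume that each $\Gamma_i$ is unobstructed, and mark on it the nodes where it meets the other pieces. Assume also that evaluation at these points, on $\prod\sP_i$, is transverse to the product $\Delta$ of the diagonals. Then $\Gamma$ is unobstructed. The locus $\sP_\Delta\subset\sP'$ where these nodes persist is the fiber product of the $\sP_i$, and it is the transverse intersection of $\sP'$ with a boundary stratum $\iota$ of $\overline M_{g,b}$.

The nodes in question map to $U\times\PP^1$, so they impose no condition on maps to the Artin fan. The proof of the ordinary splitting axiom \cite{Beh}, by the normalization sequence for $f^*T_W^{\log}$, therefore applies. It gives
\[
\iota^![\sM']^{\vir}=\sum_{\sum A_i=A}\Delta^!\prod_i[\sM'_i]^{\vir}.
\]
The pushforward of the left side is $\mu_A(\Gamma)[\sP_\Delta]$. That of the right side is $\sum\prod_i\mu_{A_i}(\Gamma_i)[\sP_\Delta]$. This proves (3) under our assumptions.

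Now let $\Gamma$ be arbitrary. A \emph{tooth} is an unramified very free rational curve in $W$, transverse to the boundary and without special points, attached at a general point of a component of $\Gamma$ in a general direction. Teeth exist because $W$ is rationally connected. Given a finite set $\Sigma$ of smooth points, attaching enough teeth makes $H^1(N(-\Sigma))$ vanish, as in \cite[\S2]{GHS}. Indeed, the teeth contribute no $H^1$ of their own. Each tooth changes the normal bundle on $\Gamma$ by an elementary modification, which imposes one general linear condition on the Serre dual of $H^1$.

Define $\mu(\Gamma)$ to be the value of $\mu$ on any unobstructed curve obtained by attaching teeth. A tooth has $\mu=1$ and a smooth evaluation map. So by the cases already proved, attaching further teeth does not change the value. Comparing two choices with a third general choice shows that $\mu(\Gamma)$ is well defined. Property (1) is clear. Property (2) follows because teeth on the special fiber extend over the base. For (3), attach teeth to each $\Gamma_i$, taking $\Sigma$ to be its set of gluing nodes. Then the transversality assumption holds.
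\end{proof}

\begin{proposition}\label{prop:product}
There are series $g_E\in\Lambda_X$, for $E\in\cE$, such that every smooth embedded test curve with special points of valuations $\ord_{E_1},\dots,\ord_{E_l}$ satisfies
\[
\mu(\Gamma)=g_{E_1}\cdots g_{E_l}.
\]
\end{proposition}

\begin{proof}
Extend $\mu$ multiplicatively to disjoint unions. Let $\Gamma$ and $\Gamma'$ each be a disjoint union of smooth embedded test curves, over a common field, with the same list $E_1,\dots,E_l$. We claim that $\mu(\Gamma)=\mu(\Gamma')$.

Choose $\ell$ so large that the contact orders at the markings, and the $1$-jets of the lifts to $Y\times\PP^1$ at the special points, are determined by $\ell$-jets in $W$. Let $J$ parameterize collections of the following data, subject to their images in $W$ being embedded and disjoint:
\begin{itemize}
\item for each $j$, an $\ell$-jet in $Y\times\PP^1$ which is \'etale over $\PP^1$ and crosses a fixed small open subset of $E_j$ transversely;
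\item for each marking of $\Gamma$ or $\Gamma'$ over $D$, an $\ell$-jet in $W$ with that contact order.
\end{itemize}
The variety $J$ is irreducible. Fix a sufficiently ample line bundle on $W$. The $n$-tuples of its sections vanishing on a collection of jets form a vector bundle over $J$. Their zero loci thus form an irreducible family, whose general member is a connected complete intersection curve.

Complete the jets of $\Gamma$ to a point of $J$ by adding general jets. Take $n$ general sections vanishing on $\Gamma$ and on the added jets. Along $\Gamma$ they give $n$ general sections of a globally generated twist of the conormal bundle, which has rank $n$. These drop rank by one, transversely, at finitely many points avoiding the boundary and the special points. At the added jets their differentials are independent. Together with Bertini's theorem, this shows that the zero locus is a nodal curve $\Gamma\cup\Gamma_{\mathrm{res}}$. The residual curve $\Gamma_{\mathrm{res}}$ is smooth, contains the added jets, and is transverse to the boundary elsewhere.

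So $\Gamma\cup\Gamma_{\mathrm{res}}$ is a test curve with the same special points as $\Gamma$. By Lemma \ref{lem:mu}(1) and (3), its multiplicity is $\mu(\Gamma)$. It is also a specialization of the generic member of our irreducible family. The jets preserve the contact orders and the lifting conditions, and transverse intersections persist. The special points of the generic member map to the generic points of the $E_j$. Hence Lemma \ref{lem:mu}(2) applies, and $\mu(\Gamma)$ equals the multiplicity of the generic member. The same holds for $\Gamma'$, which proves the claim.

Define $g_E=\mu(\Gamma_E)$, where $\Gamma_E$ is any smooth embedded test curve with one special point, of valuation $\ord_E$. A general complete intersection through a suitable jet is such a curve. As $\dim W\ge3$, the curves $\Gamma_{E_1},\dots,\Gamma_{E_l}$ can be chosen disjoint. Apply the claim to $\Gamma$ and to their union.
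\end{proof}

\begin{lemma}\label{lem:g}
The series $g_E$ have the following properties.
\begin{enumerate}
\item If $z^A$ occurs in $g_E$, then $A$ is effective and $D_i\cdot A=-\ord_E(D_i)$ for all $i$.
\item The constant term of $g_E$ is $1$ if $E$ is interior, and $0$ otherwise.
\item For fixed $A\ne0$, a tail of class $A$ can be attached at the generic point of only finitely many interior divisors.
\end{enumerate}
Consequently, $\chi_X$ is a well defined homomorphism.
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:balance}, and it gives (2) when $E$ is not interior. If $E$ is interior and $A=0$, then $\sM$ agrees with $\sP$ near the test curve, so $\mu_0=1$.

A tail attached at a point of $U$ is a stable log map with one marking of contact order zero. In a fixed class, the images of this marking form a constructible subset of $X$. If it contained the generic point, then $f^*\omega$ would be nonzero at the marking, contradicting Lemma \ref{lem:tail}. This proves (3).

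Thus, modulo any power of the maximal ideal, $g_E=1$ for all but finitely many interior $E$. A type involves only finitely many other divisors, so the product defining $\chi_X$ converges.
\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
Finiteness is Proposition \ref{prop:global}(4). The substitution $(t,\eps)\mapsto(t-\eps,-\eps)$, extended to the roots of $\eps$, exchanges $(p,q)$-disks and $(q,p)$-disks. This gives commutativity. For a $(p,0)$-disk, $\partial_s$ and a frame all preserve the ideal $(t)$. Lemmas \ref{lem:val}(1) and \ref{lem:rigid} then show that the disk is equivalent to the constant deformation. So $\nu^\m_{p,0,r}$ is $1$ if $p=r$ and $\m=0$, and is $0$ otherwise. Thus $\vartheta_0$ is a unit.

For associativity, fix $p_1,p_2,p_3,r$ and an element $\m\in\sQ$ whose part supported on $B(\ZZ)$ is $[p_1]+[p_2]+[p_3]-[r]$. No other $\m$ can occur. Choose a model $X$ adapted to $\m$, and form $\sN'$ with $k=3$ and $A=A_X(\m)$. We will show that the geometric generic fiber of $\sN'$ has finitely many points with smooth domain, and that their number is
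\begin{equation}\label{eq:assoc}
\sum_{r'}\ \sum_{\m'+\m''=\m}\nu^{\m'}_{p_1,p_2,r'}\,\nu^{\m''}_{r',p_3,r}.
\end{equation}
The number of such points is symmetric in $p_2$ and $p_3$. Together with commutativity, this gives associativity.

Let $L_1$ be the field of Puiseux series in $\eps_3$ over $\kappa$, and $L_2$ the field of Puiseux series in $\eps_2$ over $L_1$. Let $f$ be an $L_2$-point of the generic fiber with smooth domain. By properness it specializes to an $L_1$-point over $\eps_2=0$, whose horizontal component we call $f'$. This point specializes in turn to $\sN_0$. By Proposition \ref{prop:family}(2), $f'$ is an $(r',p_3)$-solution for $h$, for some $r'\in B(\ZZ)$, and $x_3$ lies on it.

Consider a point of the open disk where $f'$ has valuation $\ord_E$. By Proposition \ref{prop:family}(1), the family $f$ extends to a morphism there, so the stable limit has no tail at this point. Moreover, $f$ has valuation $\ord_E$ at a nearby unmarked point, so $E$ is interior. Hence the limit has no vertical components away from $t=0$. By Proposition \ref{prop:global}(3), $f'$ is a sliced curve over the large field $L_1$, with $Z=\{0,\eps_3\}$. A second application of Proposition \ref{prop:family}(2) shows that $f$ is a $(p_1,p_2)$-solution for $f'$. The types $\m'$ of $f$ and $\m''$ of $f'$ involve only interior divisors, and their classes add up to $A$. By \eqref{eq:mE}, $\m'+\m''=\m$.

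Conversely, suppose that $\m'+\m''=\m$. Then $X$ is adapted to both summands. A solution $f'$ of type $\m''$ is again a sliced curve. A solution $f$ of type $\m'$ for $f'$ meets $D$ only at the prescribed markings, so it is a log map with smooth domain. It specializes in two steps to $\sN_0$, and therefore lies in $\sN'$.

By Proposition \ref{prop:global}(1), the $L_2$-points with smooth domain are thus counted by \eqref{eq:assoc}. By Proposition \ref{prop:global}(3), they are isolated. So there are finitely many, and their number is the same over any algebraically closed extension of the fraction field of $\kappa[[\eps_2,\eps_3]]$.
\end{proof}

For Theorem \ref{thm2}, let $X$ be an arbitrary model. Choose $h$ as in Lemma \ref{lem:exist}, and form $\sN'$ with $k=2$, contact orders $(p,q)$, and class $A$. Write $\eps=\eps_2$. We compute the virtual degrees of the two fibers of $\sN'$.

\begin{proposition}\label{prop:special}
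The special fiber $\sN_0$ has virtual degree $N^A_{p,q,r}$.
\end{proposition}

\begin{proof}
The leading terms of $h$ at $t=0$ define a log point $\xi$ of $X$ over $\kappa$, with contact order $r$ and generator $t$. Consider a family in $\sN_0$ over a fine and saturated log scheme $S$. By Lemma \ref{lem:collision}, the node at $t=0$ persists over $S$, and the horizontal component is $h$. At the node, the log structure has the relation $tu=\lambda$, where $\lambda$ maps to zero in $\cO_S$. Since the coordinate $t$ is fixed, the torsor of lifts of $\overline\lambda$ is identified with the conormal torsor of the tree at the node. Splitting the node \cite[\S5]{ACGS} gives a punctured map of class $\beta$, and the relation $t=\lambda/u$ is exactly condition \eqref{eq:constraint}.

Conversely, given a point of $\sM(X,\beta,\xi)$, the section $\overline\lambda$ and the identification of torsors define a log curve structure on the union of the punctured curve and $\PP^1$. Condition \eqref{eq:constraint} says that the punctured map and $h$ agree at the node, so they glue. These constructions are inverse to each other, and hence
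\[
\sN_0\cong\sM(X,\beta,\xi).
\]

It remains to compare the virtual classes. Let $\fM$ be the stack of log maps to $\cX\times\PP^1$ with the same discrete data, satisfying the conditions on the $t$-coordinates of $x_1$ and the $w_j$. We work near the image of $\sN_0$, where $\fM$ is log smooth. By Lemma \ref{lem:collision}, the Cartier divisor $\fM_0=\{\eps=0\}$ is, with its stack structure, the locus where the node persists. A log map to $\cX$ is determined by its tropicalization. The splitting above therefore identifies $\fM_0$ with an open substack of
\[
\mathfrak P\times\fM^{ev}(\cX,\beta,\xi),
\]
where the smooth variety $\mathfrak P$ records the positions of the transverse markings.

Let $\sM_0$ be the stack of stable log maps to $W$ lying over $\fM_0$. Since Gysin maps commute with virtual pullback, the virtual class of $\sN_0$ is obtained by pulling $[\fM_0]$ back virtually to $\sM_0$, and then imposing $\Psi=\Psi(h)$.

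Let $H$ be the scheme of maps $\PP^1\to X$ with contact order $r$ at $0$ and with the transverse points marked. Restriction to the horizontal component factors $\sM_0\to\fM_0$ as
\[
\sM_0\to H\times\fM^{ev}(\cX,\beta,\xi)\to\mathfrak P\times\fM^{ev}(\cX,\beta,\xi).
\]
If $T$ denotes the tree, the exact sequence
\[
0\to f^*T_X^{\log}|_T(-x_{\mathrm{out}})\to f^*T_X^{\log}\to f^*T^{\log}_X|_{\PP^1}\to0
\]
gives a compatible triple of obstruction theories for these two maps and their composite. Near $h$, the scheme $H$ is smooth of the expected dimension, so its virtual class is $[H]$. By functoriality of virtual pullback \cite{Man}, the virtual class of $\sM_0$ is the pullback of $[H]\times[\fM^{ev}(\cX,\beta,\xi)]$ for the obstruction theory $R\pi_*(f^*T_X^{\log}|_T(-x_{\mathrm{out}}))$. The condition on $\Psi$ factors through $H$, where it cuts out the reduced point $h$. What remains is the class defining $N^A_{p,q,r}$.
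\end{proof}

\begin{proposition}\label{prop:generic}
The virtual degree of the geometric generic fiber $\sN'_L$ is the coefficient of $z^A$ in $\sum_\m\nu^\m_{p,q,r}\chi_X(\m)$. Only finitely many $\m$ contribute to this coefficient.
\end{proposition}

\begin{proof}
A point of $\sN'_L$ specializes to $\sN_0$. By Proposition \ref{prop:family}(2), it consists of the graph $\Gamma_f$ of a $(p,q)$-solution $f$, carrying all the markings, together with tails at points of the open disk whose valuations come from $\cE$. Conversely, any log map of this form with the right class specializes to $\sN_0$, and so lies in $\sN'_L$.

Fix a solution $f$, of type $\m$. Call a point of the open disk with valuation $\ord_E$ special if $E$ is not interior, or if a tail of some class $A'$ with $A-A'\in Q_X$ can be attached at the generic point of $E$. By Lemma \ref{lem:g}(3), there are finitely many special points. They make $\Gamma_f$ a smooth embedded test curve. The locus in $\sN'_L$ with horizontal component $f$ is $\sM_{\Gamma_f}$, for the class $A-A_X(\m)$.

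A deformation of $\Gamma_f$ in $\sP$ is again a graph. Once the positions of $x_1$, $x_2$ and the $w_j$ are fixed, its deformation theory is governed by $\cT_f$. By Proposition \ref{prop:global}(3), $\Gamma_f$ is therefore unobstructed, and these positions together with $\Psi$ are \'etale coordinates on $\sP$. They are precisely the functions cutting $\sN_L$ out of $\sM_L$. By Lemma \ref{lem:local} and \eqref{eq:slice}, $\sM_{\Gamma_f}$ is open and closed in $\sN'_L$, and has virtual degree $\mu_{A-A_X(\m)}(\Gamma_f)$.

By Proposition \ref{prop:product}, this degree is the coefficient of $z^A$ in $z^{A_X(\m)}\prod_j g_{E_j}$, where the product runs over the special points. The other factors of $\chi_X(\m)$ do not affect this coefficient, by our choice of special points. Since $\sN'_L$ is of finite type, only finitely many of the $\sM_{\Gamma_f}$ are nonempty. There are $\nu^\m_{p,q,r}$ solutions of type $\m$, by Proposition \ref{prop:global}(1). Summing over $f$ gives the result.
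\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The homomorphism $\chi_X$ exists by Lemma \ref{lem:g}. Since $\sN'$ is proper over the $\eps$-line, its two fibers have the same virtual degree. Propositions \ref{prop:special} and \ref{prop:generic} therefore give \eqref{eq:main}, one coefficient at a time. For given $p$, $q$ and $A$, the balancing condition allows only finitely many $r$. So modulo any power of the maximal ideal of $\Lambda_X$, the specialized product $\vartheta_p\cdot\vartheta_q$ is a finite sum, and it is the product of Gross and Siebert.
\end{proof}

\section{Crepant transformations of intrinsic mirrors}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $H=\sum b_iD_i$ be nef, with all $b_i>0$. If $E$ is not interior and $z^A$ occurs in $g_E$, then Lemma \ref{lem:g}(1) gives $H\cdot A=-\ord_E(H)<0$. This is impossible, since $A$ is effective. So $g_E=0$, and only types to which $X$ is adapted contribute to \eqref{eq:main}.

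For interior $E$, the series $g_E$ is a unit. Put
\[
\Phi(z^A)=z^A\prod_{E\text{ interior}}g_E^{E\cdot A},\qquad G_p=\prod_{E\text{ interior}}g_E^{\,p(E)}.
\]
These products converge by Lemma \ref{lem:g}(3). The map $\Phi$ is an automorphism of $\Lambda_X$, because it induces the identity on the associated graded ring. For an adapted type of $(p,q)$-disk over an arc of valuation $r$, formula \eqref{eq:mE} gives
\[
\chi_X(\m)=\frac{G_r}{G_pG_q}\,\Phi\bigl(z^{A_X(\m)}\bigr).
\]
Hence the elements $G_p\vartheta_p$ of $R_{(X,D)}$ multiply with structure constants obtained by applying $\Phi$ to those of $R^{\mathrm{disk}}_{(X,D)}$. This proves (1).

A tail attached at an interior divisor has $H$-degree zero, and so each of its components has $H$-degree zero. A component which meets $U$ is therefore contained in $U$. By connectedness, the whole tail lies in $U$. Under the hypothesis of (2) there are no such tails, so $g_E=1$ for every interior $E$.

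In (3), the two models have the same interior divisors. They are therefore adapted to the same types, and the numbers $\nu^\m_{p,q,r}$ do not depend on the model.
\end{proof}

\begin{example}\label{ex:A1}
Let $X$ be a surface and $E\subset U$ a smooth complete rational curve, so that $E^2=-2$. Take a test curve $\Gamma$ with one special point $y$, of valuation $\ord_E$. After attaching teeth, we may assume that $H^1(N_\Gamma(-y))=0$. The only tail of class $[E]$ is $E$ itself, whose normal bundle in $W$ is $\cO(-2)\oplus\cO$. Since $\Gamma$ crosses $E$ transversely, the normal bundle of $\Gamma\cup E$ restricts to $\cO(-1)\oplus\cO$ on $E$. So $\Gamma\cup E$ is unobstructed. Thus $\sM'$ is smooth of the expected dimension and maps bijectively to $\sP'$, and the coefficient of $z^{[E]}$ in $g_E$ is $1$.
\end{example}

\end{document}
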